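\documentclass[english]{iopart}
\expandafter\let\csname equation*\endcsname\relax
\expandafter\let\csname endequation*\endcsname\relax
\usepackage{amsmath,amssymb,amsthm,url}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}
\newtheorem{proposition}{Proposition}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\fp}[1]{\langle #1\rangle}

\begin{document}

\title[Christol's conjecture for almost all hypergeometric series]
{\Large Christol's conjecture for almost all hypergeometric series}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We show that almost all globally bounded hypergeometric series $\,_nF_{n-1}$ of any given order $n$ and any given height $h$ are diagonals of rational functions. Among the series whose parameters have a common denominator at most $X$, the proportion of possible exceptions is $O(X^{-3})$. This follows from a deformation criterion: a series of height $h$ is a diagonal as soon as it belongs to a family of globally bounded series with $h-2$ free parameters. The proof turns the free parameters into new variables, and shows that the resulting multivariate system comes from a family of curves.
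\end{abstract}

\noindent{\bf AMS Classification scheme numbers}: 33C20, 33C70, 14D07, 13F25

\section{Introduction}

Lattice Green functions, the $n$-fold integrals of the Ising model and many generating functions of combinatorics satisfy linear differential equations and have integer Taylor coefficients. Both properties are explained by the fact that these series are {\em diagonals of rational functions}~\cite{Big}. Indeed every diagonal $f\in\Q[[x]]$ is
\begin{itemize}
\item {\em D-finite}: it is annihilated by a non-zero linear differential operator with polynomial coefficients;
\item {\em globally bounded}: it converges near $0$, and $d\,f(c\,x)\in\Z[[x]]$ for some positive integers $c$ and $d$.
\end{itemize}
Christol's conjecture~\cite{Ch86} asserts the converse. It is still open (see~\cite{Litt} for a recent account). Hypergeometric series have always been its main test, because their global boundedness is decided by an elementary criterion which gives no hint of a rational function.

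Abdelaziz, Koutschan and Maillard~\cite{AKM} resolved two of the test cases by computing the diagonal of $(1-x-y)^{a}/(1-x-y-z)$, and Bostan and Yurkevich~\cite{BY} extended their identity to products of powers of nested linear forms. In these identities the exponents are arbitrary, so the series concerned move in families.

In this paper we prove that moving in a large enough family is, by itself, a sufficient reason for being a diagonal. No identity and no classification of the families is needed. We deduce that {\em Christol's conjecture holds for almost all hypergeometric series of every order and every height}. We do not prove it for all hypergeometric series. What is left, in a given order and a given height $h$, is contained in finitely many families with at most $h-3$ parameters, whereas the globally bounded series include families with $h$ parameters.

\section{Recalls on hypergeometric series and on Christol's conjecture}

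\subsection{Diagonals, order and height}

The diagonal of $g=\sum g_{i_1,\ldots,i_k}\,z_1^{i_1}\cdots z_k^{i_k}$ is $\mathrm{Diag}(g)=\sum_i g_{i,\ldots,i}\,x^i$. We call $f\in\Q[[x]]$ a diagonal if $f=\mathrm{Diag}(g)$ for a rational function $g$ over $\Q$ that is regular at the origin. Diagonals are closed under the Hadamard product. By Denef and Lipshitz~\cite[Theorem 6.2]{DL}, the diagonal of an algebraic power series in $k$ variables is the diagonal of a rational function in $2k$ variables.

Fix $n\ge h\ge 1$ and put $m=n-h$. We write $\fp{a}$ for the fractional part of $a$. A rational point
\[
P=(\alpha_1,\ldots,\alpha_n;\ \beta_1,\ldots,\beta_m)\in(\R/\Z)^{n+m}
\]
is called {\em reduced} if none of its coordinates is zero and $\alpha_i\neq\beta_j$ for all $i,j$. Its {\em denominator} is its order in the group $(\R/\Z)^{n+m}$. Taking the coordinates in $(0,1)$, we attach to $P$ the series
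\begin{equation}\label{fP}
f_P={}_nF_{n-1}\bigl([\alpha_1,\ldots,\alpha_n],[\beta_1,\ldots,\beta_m,1,\ldots,1],x\bigr)
=\sum_{k\ge0}\frac{\prod_i(\alpha_i)_k}{\prod_j(\beta_j)_k\cdot k!^{\,h}}\,x^k .
\end{equation}
It has {\em order} $n$ and {\em height} $h$. With $\theta=x\,d/dx$, it is annihilated by
\begin{equation}\label{LP}
L_P=\theta^h\prod_j(\theta+\beta_j-1)-x\prod_i(\theta+\alpha_i).
\end{equation}
This Fuchsian operator is irreducible. Its local monodromy at $0$ has a single Jordan block for the eigenvalue $1$. This block has size $h$, and its eigenvector is $f_P$~\cite{BH,Katz}.

\subsection{Christol's criterion}

For a real point $Q=(\alpha;\beta)$ with no zero coordinate, and for $\sigma\in(0,1)$ different from all its coordinates, put
\begin{equation}
\Delta_Q(\sigma)=\#\{i:\fp{\alpha_i}<\sigma\}-\#\{j:\fp{\beta_j}<\sigma\}.
\end{equation}
Let $\Omega$ be the set of such points $Q$ for which $\Delta_Q$ takes a negative value. It is {\em open} in $(\R/\Z)^{n+m}$. The {\em conjugates} of a rational point $P$ are the points $uP$ with $u$ prime to the denominator of $P$. Christol's criterion~\cite{Ch86} states that, for $P$ reduced,
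\begin{equation}\label{crit}
f_P \text{ is globally bounded}\iff\text{no conjugate of $P$ lies in }\Omega .
\end{equation}

A {\em family} of dimension $d$ through a reduced point $P$ is a set $P+S$, where $S$ is a closed connected subgroup of dimension $d$. It can be parametrized as
\begin{equation}\label{family}
\alpha_i+A_i(y),\qquad \beta_j+B_j(y),\qquad y\in(\R/\Z)^d,
\end{equation}
where the integral linear forms $A_i,B_j$ embed $\Z^d$ as a primitive sublattice of $\Z^{n+m}$. We call the family {\em bounded} if $f_Q$ is globally bounded for every reduced point $Q$ in it. For a bounded family,
\begin{equation}\label{miss}
(uP+S)\cap\Omega=\emptyset\qquad\text{for every conjugate $uP$ of $P$.}
\end{equation}
Indeed the reduced points are dense in $uP+S$, each of them is conjugate to a reduced point of $P+S$, and $\Omega$ is open.

\subsection{Resolved and unresolved cases}

If $h=n$, then $f_P$ is a Hadamard product of binomial series. If $h=1$, a globally bounded $f_P$ is algebraic~\cite{BH}, hence a diagonal~\cite{Fur}. The difficulty lies between these two extremes. It already appears for Christol's example
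\begin{equation}\label{historic}
{}_3F_2\bigl([1/9,\,4/9,\,5/9],\,[1/3,\,1],\,x\bigr),
\end{equation}
and for the longer list of~\cite{Big}. The identities of~\cite{AKM,BY} settle a part of that list, but not (\ref{historic}). Under a conjecture on Gamma values, Hadamard products of algebraic series do not give all globally bounded hypergeometric series~\cite{RR}. Harder and Kramer-Miller~\cite{HKM} have bounded from below the number of variables that a representation as a diagonal requires.

Our proof builds on the following earlier ideas.
\begin{itemize}
\item Christol~\cite{Ch85} showed that periods of maximal logarithmic order are diagonals (see also~\cite[Chapter IX]{Andre}).
\item The function $\Delta_P$ governs the Hodge numbers of $L_P$~\cite{CG,Fed}, and $L_P$ can be realized on toric hypersurfaces~\cite{BCM}. Rodriguez Villegas~\cite{RV} related the integrality of factorial ratios to the vanishing of Hodge numbers of these hypersurfaces. The passage from Hodge level one to abelian varieties is used in the same way in~\cite{Del72}.
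\item Loeser and Sabbah~\cite{LS}, and Gabber and Loeser~\cite{GL}, characterized multivariate hypergeometric systems by their Euler characteristic.
\item The organization of integral factorial ratios into finitely many families appears in~\cite{Bor}.
\end{itemize}

\section{The main results}

\begin{theorem}\label{main}
Let $n\ge h\ge1$. There are finitely many families, each of dimension at most $h-3$, outside of which every globally bounded series $f_P$ of order $n$ and height $h$ is the diagonal of a rational function.

Moreover, let $B(X)$ be the number of reduced points $P$ of denominator at most $X$ such that $f_P$ is globally bounded. Let $E(X)$ be the number of these points such that $f_P$ is not a diagonal. Then, as $X\to\infty$,
\begin{equation}
B(X)\gg X^{h+1},\qquad E(X)=O(X^{h-2}),\qquad E(X)/B(X)=O(X^{-3}),
\end{equation}
with constants depending only on $n$ and $h$.
\end{theorem}

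Theorem~\ref{main} is deduced from the following criterion, which applies to individual series.

\begin{theorem}\label{deform}
Let $f_P$ be a series of height $h$. If $P$ lies in a bounded family of dimension at least $h-2$, then $f_P$ is the diagonal of a rational function in $2h$ variables.
\end{theorem}

For $h\le2$ there are no exceptions, so (\ref{historic}) and all the $\,_3F_2$ series listed in~\cite{Big} are diagonals. As an example in height four, take rational numbers $0<b<a$ with $a+b<1$, and consider
\begin{equation}\label{example}
{}_5F_4\bigl([a,\ b,\ a+b,\ a-b,\ 1-2b],\ [1/2,\,1,\,1,\,1],\ x\bigr).
\end{equation}
For real $a,b$, the five numbers $a,\,b,\,a+b,\,a-b,\,-2b$ never have all their fractional parts in $(0,1/2)$. Indeed the first four conditions give $\fp b<\fp a$ and $\fp a+\fp b<1/2$, whence $\fp{-2b}>1/2$. Changing signs, they never have all their fractional parts in $(1/2,1)$ either. By (\ref{crit}) this two-parameter family is bounded, so (\ref{example}) is a diagonal.\footnote{If an upper parameter equals $1/2$, the series is a Hadamard product of binomial series.}

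We now prove Theorem~\ref{deform}. By Section~\ref{periods}, it is enough to find $L_P$ in the cohomology of a family of varieties of dimension $h-1$. Euler's integral only gives dimension $n-1$. Our varieties will have $h-2$ dimensions supplied by the free parameters, and one more supplied by a curve.

The case $h=1$ was recalled above, so let $h\ge2$. Replacing $S$ by a subgroup, we may assume that the family (\ref{family}) has dimension exactly $d=h-2$. We put $r=d+1=h-1$, and we let $N$ be the denominator of $P$.

\subsection{From free parameters to a sheaf on a torus}

Let $T=(\C^*)^r$, with coordinates $t_0,\ldots,t_d$. We use perverse sheaves with complex coefficients, which we identify with regular holonomic $D$-modules. The {\em constituents} of a constructible complex are the composition factors of its perverse cohomology sheaves. The {\em Mellin transform} of a $D$-module $\cG$ on $T$ is $\C(s)\otimes_{\C[s]}\cG$, where $s_j=-t_j\,\partial/\partial t_j$. It is an exact functor, and the monomial $t^v$ acts on it as a shift $s\mapsto s+v$. We need four known facts about a perverse sheaf $\cG$ on $T$.
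\begin{itemize}
\item[(F1)] The Euler characteristic $\chi(T,\cG)$ equals the dimension over $\C(s)$ of the Mellin transform~\cite{LS}. In particular it is non-negative.
\item[(F2)] For a generic rank one local system $\mathcal K$, the groups $H^i_c(T,\cG\otimes\mathcal K)$ and $H^i(T,\cG\otimes\mathcal K)$ vanish for $i\ne0$. For $i=0$ the natural map between them is an isomorphism~\cite{GL}.
\item[(F3)] If $\cG$ is simple and $\chi(T,\cG)=0$, then $\cG=\mathcal K\otimes q^*\cG'[1]$. Here $q:T\to T/T_1$ is the quotient by a one-dimensional subtorus, $\mathcal K$ is a rank one local system, and $\cG'$ is perverse~\cite{GL,LMW}.
\item[(F4)] If $\sum n_Z\,\Lambda_Z$ is the characteristic cycle of $\cG$, then $\chi(T,\cG)=\sum n_Z\,\delta_Z$. Here $n_Z\ge0$, and $\delta_Z\ge0$ is the degree of the projection of the conormal variety $\Lambda_Z$ to the space of invariant one-forms~\cite{FK}.
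\end{itemize}

Write $s=(s_0,y)$. Let $M=2n+2m+h$, and let $e_k(s)=c_k+\ell_k(s)$, with $\ell_k$ linear and $1\le k\le M$, be the following affine forms:
\begin{equation}\label{forms}
\begin{array}{lll}
\alpha_i+A_i(y)+s_0,\qquad & -\alpha_i-A_i(y)\qquad & (1\le i\le n),\\[2pt]
-\beta_j-B_j(y)-s_0, & \beta_j+B_j(y) & (1\le j\le m),\\[2pt]
-s_0 & & (h\text{ times}).
\end{array}
\end{equation}
Their sum is zero, and none of them is a constant integer. The map $\ell=(\ell_k)$ embeds $\Z^r$ as a primitive sublattice of $\Z^M$. Define
\begin{equation}
U=\Bigl\{z\in(\C^*)^M/\C^*\ :\ \sum_k z_k=0\Bigr\},\qquad
\pi(z)^v=\prod_k z_k^{\ell_k(v)}\quad(v\in\Z^r).
\end{equation}
The second formula defines a homomorphism $(\C^*)^M/\C^*\to T$, whose restriction to $U$ we denote by $\pi$. Let $\cL$ be the rank one local system on $U$ attached to the algebraic function $\prod z_k^{c_k}$.

\begin{lemma}\label{sheaf}
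The complex $R\pi_*\cL[M-2]$ has exactly one constituent $\cS$ of non-zero Euler characteristic, counted with multiplicity. One has $\chi(T,\cS)=1$, and the Mellin transform of $\cS$ is
\begin{equation}\label{gamma}
\C(s)\cdot G(s),\qquad G(s)=\prod_k\Gamma(e_k(s)).
\end{equation}
Moreover $\cS$ is a constituent of the image of ${}^p\!H^0(R\pi_!\cL[M-2])\to{}^p\!H^0(R\pi_*\cL[M-2])$.
\end{lemma}

\begin{proof}
The variety $U$ is the complement of $M$ hyperplanes in general position in $\mathbb P^{M-2}$, so $|\chi(U)|=1$. For generic $s$, the function $\prod z_k^{e_k(s)}$ has non-trivial monodromy around each hyperplane. Its twisted cohomology groups with and without compact support therefore coincide. They form a line, placed in degree $M-2$.

The Mellin transform of the direct image is the corresponding twisted de Rham cohomology over $\C(s)$~\cite{LS}. By Dirichlet's beta integral and the reflection formula, its shift operators are those of (\ref{gamma}). With (F1), this gives the first assertions.

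By (F2), the isomorphism between the two lines factors through the twisted cohomology of the image in the statement. That image thus has non-zero Euler characteristic, so it has $\cS$ as a constituent.
\end{proof}

Let $\varphi:T\to\C^*$ be the map $x=(-1)^n/t_0$. We say that $L_P$ {\em occurs} in a complex on the $x$-line if the local system of solutions of $L_P$, or its dual, is a composition factor of a cohomology sheaf of the complex on some dense Zariski open set.

\begin{lemma}\label{push}
The operator $L_P$ occurs in $R\varphi_*\cS$.
\end{lemma}

\begin{proof}
None of the forms $e_k(s_0,0)$ is a constant integer, so the proof of Lemma~\ref{sheaf} also applies to the map $t_0\circ\pi$. Hence $R(\varphi\circ\pi)_*\cL$ has a single constituent of non-zero Euler characteristic. In the variable $t_0$, its Mellin transform is generated by
\[
\Gamma(-s_0)^h\prod_i\Gamma(s_0+\alpha_i)\prod_j\Gamma(-s_0-\beta_j).
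\]
This is also the Mellin transform of the $D$-module defined by (\ref{LP}), which is simple because $P$ is reduced~\cite[Chapter 3]{Katz}. Two simple modules with the same one-dimensional Mellin transform are isomorphic: both embed in it, and two non-zero $\C[s_0]$-submodules of a line over $\C(s_0)$ have a non-zero intersection.

Let $\mathbb H$ be the generic local system of this constituent. It is the solution system of $L_P$ or its dual, so it is irreducible of rank $n\ge2$. The other constituents have rank one by (F3).

For a complex $\cG$ on $T$, let $\mathrm{mult}(\cG)$ be the alternating sum of the generic multiplicities of $\mathbb H$ in the sheaves $R^i\varphi_*\cG$. This number is additive in exact triangles, and we have just seen that $\mathrm{mult}(R\pi_*\cL)=\pm1$.

It vanishes on every sheaf $\cG$ of the form (F3). Indeed, if $\varphi$ is not constant on $T_1$, the sheaves $R^i\varphi_*\cG$ are invariant under all translations of $\C^*$, up to isomorphism. They are then local systems on $\C^*$, and their composition factors have rank one. If $\varphi$ is constant on $T_1$, it factors through $q$. Choosing a splitting $T\simeq T_1\times T/T_1$, we see that $Rq_*\cG$ is the tensor product of a complex on $T/T_1$ with $R\Gamma(T_1,\mathcal K)$, and the latter has Euler characteristic zero.

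By Lemma~\ref{sheaf}, it follows that $\mathrm{mult}(\cS)=\pm1$.
\end{proof}

\subsection{The support of the sheaf}

The simple sheaf $\cS$ is the intermediate extension of an irreducible local system $V$ on a smooth open part of an irreducible subvariety $Z\subset T$. We now use the boundedness of the family for the first time.

\begin{lemma}\label{support}
Either $Z=T$, or $V$ has rank one.
\end{lemma}

\begin{proof}
Consider the Horn--Kapranov map~\cite{Kap}, that is, the rational map $\Psi$ from $\C^r$ to $T$ given by
\begin{equation}
\Psi(s)^v=\prod_{\ell_k\ne0}\ell_k(s)^{\ell_k(v)}\qquad(v\in\Z^r).
\end{equation}

{\em Step 1: $Z$ contains the image of $\Psi$.} Let $F$ be a Laurent polynomial that vanishes on $Z$. Choose an element of the $D$-module $\cS$ whose image $R(s)\,G(s)$ in (\ref{gamma}) is non-zero. It is killed by some power $F^e=\sum_v b_v\,t^v$. Thus
\[
\sum_v b_v\,\frac{R(s+v)}{R(s)}\,\frac{G(s+v)}{G(s)}=0 .
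\]
Let $s$ tend to infinity along a generic ray. Since $\sum\ell_k=0$, the left-hand side tends to $F(\Psi(s))^e$. So $F\circ\Psi=0$.

{\em Step 2: a positivity property.} Let $\lambda$ be a primitive linear form on $\Z^d$, taken up to sign, such that some $A_i$ or $B_j$ is a non-zero multiple of $\lambda$. Write all these multiples as $A_i=\mu_i\lambda$ for $i\in I$, and $B_j=\nu_j\lambda$ for $j\in J$. We claim that
\begin{equation}\label{wpos}
w_\lambda=\#I-\#J>0 .
\end{equation}
For $a\in[0,1)$ put
\[
I_a=\{i\in I:\alpha_i+\mu_ia\in\Z\},\qquad J_a=\{j\in J:\beta_j+\nu_ja\in\Z\}.
\]
At a generic point of the hyperplane $\lambda(y)=a$, the integers among the parameters (\ref{family}) are exactly those indexed by $I_a$ and $J_a$. Fix an integer $\kappa\ge1$. Move to a nearby point $Q$ of the family with $\lambda(y)=a\pm\varepsilon$, and evaluate $\Delta_Q$ at $\sigma=(\kappa+\tfrac12)\,\varepsilon$. For small $\varepsilon>0$, condition (\ref{miss}) gives
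\[
D_a^{\pm}(\kappa):=\#\{i\in I_a:0<\pm\mu_i\le\kappa\}-\#\{j\in J_a:0<\pm\nu_j\le\kappa\}\ \ge\ 0 .
\]
An index $i\in I$ belongs to $I_a$ for exactly $|\mu_i|$ values of $a$, and $1/|\mu_i|=\sum_{\kappa\ge|\mu_i|}1/(\kappa(\kappa+1))$. The same holds for $j\in J$. Therefore
\[
w_\lambda=\sum_a\ \sum_{\kappa\ge1}\frac{D_a^+(\kappa)+D_a^-(\kappa)}{\kappa(\kappa+1)}\ \ge\ 0 .
\]
If $w_\lambda=0$, then all the $D_a^\pm(\kappa)$ vanish, so the multisets $(\mu_i)_{i\in I_a}$ and $(\nu_j)_{j\in J_a}$ agree for every $a$. They are non-empty for some $a$. This gives $i\in I_a$ and $j\in J_a$ with $\mu_i=\nu_j$, whence $\alpha_i\equiv\beta_j \bmod \Z$. Since $P$ is reduced, this is impossible, and (\ref{wpos}) follows.

{\em Step 3: the image of $\Psi$ has dimension at least $r-1$.} The Jacobian matrix of $\log\Psi$ at $s$ is the matrix of the quadratic form $v\mapsto\sum_{\ell_k\neq0}\ell_k(v)^2/\ell_k(s)$. Restrict this form to the vectors $v=(0,\eta)$, take $y$ real and generic, and let $s_0\to0$. By (\ref{forms}) the form becomes
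\begin{multline*}
-s_0\Bigl(\sum_{A_i\ne0}\frac{A_i(\eta)^2}{A_i(y)^2}-\sum_{B_j\ne0}\frac{B_j(\eta)^2}{B_j(y)^2}\Bigr)+O(s_0^2)\\
=-s_0\sum_\lambda w_\lambda\,\frac{\lambda(\eta)^2}{\lambda(y)^2}+O(s_0^2).
\end{multline*}
The forms $\lambda$ span the dual of $\R^d$. By (\ref{wpos}), the restricted form is negative definite for small $s_0>0$. The Jacobian therefore has rank at least $d=r-1$.

{\em Step 4.} Suppose that $Z\neq T$. By Steps 1 and 3, $Z$ is the closure of the image of $\Psi$. Now
\[
\sum_j s_j\,d\log\Psi_j=\sum_k d\ell_k=0 .
\]
So, for generic $s$, the invariant form $\sum s_j\,dt_j/t_j$ is conormal to $Z$ at $\Psi(s)$. This means that $\delta_Z\ge1$. The multiplicity of $\Lambda_Z$ in the characteristic cycle of $\cS$ is the rank of $V$. Since $\chi(T,\cS)=1$, this rank is one by (F4).
\end{proof}

\subsection{From the sheaf to a family of curves}

We use the following theorem of Batyrev~\cite[Sections 7--9]{Bat}. Let $W$ be a hypersurface in a torus of dimension $w+1\ge2$. Assume that its Newton polytope $\Pi$ has full dimension, and that $W$ is non-degenerate with respect to $\Pi$, as is the case for generic coefficients. Then the part of Hodge type $(w+1-i,\,i-1)$ of the lowest weight piece of $H^w(W)$ is a quotient of the span of the monomials in the {\em interior} of $i\,\Pi$. The quotient map is defined by residues, so it is equivariant under every finite subgroup of the torus that preserves the equation of $W$.

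\begin{lemma}\label{curves}
If $Z=T$, then on some dense open subset of $T$ the local system $V$ is a direct summand of the first cohomology of a family of smooth projective curves.
\end{lemma}

\begin{proof}
The generic fibre $U_t$ of $\pi$ has dimension
\[
w=M-2-r=2(n+m)-1 .
\]
For $u$ prime to $N$, let $V_u$ be the image of $H^w_c(U_t,\cL^u)\to H^w(U_t,\cL^u)$. These spaces form local systems on a dense open set $T^0\subset T$, and $V$ is a composition factor of $V_1$ by Lemma~\ref{sheaf}.

Consider the cyclic cover of $U$ of degree $N$ that trivializes $\cL$. In the image of $H^w_c\to H^w$ for its fibres, the sum of the $V_u$ over $u\in(\Z/N)^\times$ is the part on which the covering group acts by primitive characters. After shrinking $T^0$, this sum is thus the complexification of a polarizable variation of rational Hodge structures $\mathbb V$ of weight $w$, which has an invariant lattice. We claim that its only possible Hodge types are
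\begin{equation}\label{types}
(n+m,\ n+m-1)\qquad\text{and}\qquad(n+m-1,\ n+m).
\end{equation}

Let $\Lambda=\Z^M/\ell(\Z^r)$, graded by the sum of the coordinates. Let $\Lambda_0$ be its part of degree zero, and let $a_k\in\Lambda$ be the class of the $k$-th basis vector. Up to a translation, $U_t$ is a hypersurface in the torus with character group $\Lambda_0$. It is defined by a linear combination of the monomials $a_k$. For generic $t$ the coefficients are generic, up to the action of that torus. The cone over the Newton polytope is spanned by the $a_k$, and it has full dimension.

Pull the hypersurface back by the $N$-th power map of the torus. This replaces $\Lambda$ by $\Lambda+\frac1N\Lambda_0$. The cohomology of $\cL^u$ becomes an isotypic component, which corresponds to the monomials in the class of $\pm u\,c$ modulo $\Lambda$, where $c=(c_k)$. The sign depends on conventions, and it does not matter since $u$ is arbitrary.

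Suppose that $\mathbb V$ has a component of type $(w+1-i,\,i-1)$. By Batyrev's theorem, for some $u$ prime to $N$, the class of $u\,c$ contains a point of degree $i$ in the interior of the cone. Such a point can be written $\sum\xi_k\,a_k$ with all $\xi_k>0$. Hence there is $s\in\R^r$ such that
\[
\xi_k\equiv u\,c_k+\ell_k(s)\bmod\Z,\qquad \sum_k\xi_k=i .
\]
Adding to $\xi$ a small vector of $\ell(\R^r)$ does not change its sum. Since $u\,c_k\notin\Z$ whenever $\ell_k=0$, we may therefore assume that no $\xi_k$ is an integer.

Let $Q=(\alpha';\beta')=uP+(A(y);B(y))$ and $\sigma=\fp{-s_0}$. Then $Q$ has no zero coordinate, and $\sigma$ is different from its coordinates. Grouping the terms as in (\ref{forms}), we have
\begin{align*}
\fp{\alpha'_k-\sigma}+\fp{-\alpha'_k}&=1-\sigma+\mathbf 1_{\fp{\alpha'_k}<\sigma}&&(1\le k\le n),\\
\fp{\sigma-\beta'_j}+\fp{\beta'_j}&=1+\sigma-\mathbf 1_{\fp{\beta'_j}<\sigma}&&(1\le j\le m),
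\end{align*}
and the last $h$ forms contribute $h\,\sigma$. Since $n=m+h$, we obtain
\begin{equation}
i\ \ge\ \sum_k\fp{\xi_k}\ =\ n+m+\Delta_Q(\sigma)\ \ge\ n+m ,
\end{equation}
where the last inequality is (\ref{miss}). So the second Hodge index $i-1$ is at least $n+m-1$. By Hodge symmetry the same holds for the first index. This proves (\ref{types}).

A Tate twist of $\mathbb V$ is therefore a polarizable variation of type $(1,0),(0,1)$. It is the first cohomology of an abelian scheme over $T^0$~\cite[4.4.3]{Hodge2}. Every abelian variety over the infinite field $\C(T)$ is an isogeny factor of the Jacobian of a curve over that field. Spreading out such a curve, and using the semisimplicity of the monodromy~\cite[4.2.6]{Hodge2}, we obtain the lemma.
\end{proof}

\subsection{Proof of the theorems}

\begin{proof}[Proof of Theorem~\ref{deform}]
We first construct a smooth quasi-projective variety $Y$ of dimension at most $h$, with a projective morphism $\rho:Y\to T$, such that a shift of $\cS$ is a direct summand of $R\rho_*\C$.

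If $Z=T$, we take for $Y$ a smooth model, projective over $T$, of the family of curves of Lemma~\ref{curves}. It has dimension $r+1=h$.

If $Z\ne T$, then $V$ has rank one by Lemma~\ref{support}. On a dense open subset of $Z$ it is a composition factor of a cohomology sheaf of $R\pi_!\cL$. By resolution of singularities, it is then a factor of the cohomology of a smooth projective family. Hence it has finite order~\cite[4.2.8]{Hodge2}. We take for $Y$ a resolution of a finite cover of $Z$ that trivializes $V$.

In both cases the decomposition theorem~\cite{BBD} gives the required direct summand. By Lemma~\ref{push}, the operator $L_P$ occurs in $R(\varphi\circ\rho)_*\C$. The generic fibre of $\varphi\circ\rho$ is smooth, of dimension at most $h-1$. The series $f_P$ is the eigenvector of a Jordan block of size $h$ of the local monodromy at $0$. Proposition~\ref{christol} below, with $k=h-1$, completes the proof.
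\end{proof}

\begin{proof}[Proof of Theorem~\ref{main}]
By Proposition~\ref{finite} of the Appendix, the reduced points $P$ with $f_P$ globally bounded lie in finitely many bounded families. Theorem~\ref{deform} applies to those of dimension at least $h-2$. This proves the first assertion.

A family of dimension $d$ has at most $q^d$ points whose denominator divides $q$. It thus has $O(X^{d+1})$ points of denominator at most $X$. Taking $d\le h-3$ gives $E(X)=O(X^{h-2})$.

For the lower bound, take rational numbers $a,a_1,\ldots,a_{h-1}$ in $(0,1)$, and consider the coefficients
\begin{equation}\label{binomials}
\frac{(a)_{(m+1)k}}{(a)_{mk}\,k!}\ \prod_{i=1}^{h-1}\frac{(a_i)_k}{k!}\,.
\end{equation}
Each factor is a binomial coefficient whose upper entry is rational with a fixed denominator, so the generating series is globally bounded. After rescaling $x$, it is the series $f_P$ in which the $\alpha$'s are the $a_i$ and the $(a+j)/(m+1)$ for $0\le j\le m$, and the $\beta$'s are the $(a+j)/m$ for $0\le j<m$. The point $P$ is reduced unless some $a_i$ equals some $\beta_j$. This gives $\gg X^{h+1}$ reduced points of denominator at most $X$.
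\end{proof}

The series (\ref{binomials}) were already known to be diagonals. They serve only to measure the size of the set of globally bounded series.

\section{Periods versus diagonals}\label{periods}

A solution of a telescoper is a period over an arbitrary cycle, while a diagonal is a period over a small torus. This distinction is stressed in~\cite{AKM}. The two notions meet when the local monodromy is as large as the dimension allows. This result is due to Christol~\cite{Ch85} (see also~\cite[Chapter IX]{Andre}). We include a proof of the form used above.

\begin{proposition}\label{christol}
Let $k\ge1$. Let $L$ be an irreducible Fuchsian operator that occurs in the cohomology of a family of smooth quasi-projective complex varieties of dimension at most $k$ over an open part of the $x$-line. Let $\mathcal N$ be the logarithm of the unipotent part of the local monodromy at $0$. If $f\in\Q[[x]]$ is a non-zero solution of $L$ in the image of $\mathcal N^k$, then $f$ is the diagonal of a rational function over $\Q$ in $2k+2$ variables.
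\end{proposition}

\begin{proof}
Compactify the generic fibre by a normal crossing divisor. By the weight spectral sequence, $L$ occurs in the cohomology $H^j$ of a smooth projective family $\mathcal X$ of relative dimension $k'\le k$. By the monodromy theorem and Poincar\'e duality, $\mathcal N^{i+1}=0$ on $H^j$ for $i=\min(j,2k'-j)$. Since $\mathcal N^k\ne0$, we have $j=k'=k$.

The local system $H_k(\mathcal X_x,\C)$ is semisimple and self-dual, so it contains the solution system of $L$ as a direct summand. The projection onto this summand sends cycles to functions of moderate growth. By the regularity of the Gauss--Manin connection, it is given by integration against a class $\omega$ in the algebraic de Rham cohomology of the generic fibre. Thus $f=\int_\gamma\omega$, with $\gamma$ in the image of $\mathcal N^k$.

After a base change $x=\tau^e$, the family has a semistable model at $\tau=0$~\cite{KKMS}. At a point where $k+1$ components of the special fibre meet, there are \'etale coordinates $z_0,\ldots,z_k$ with $\tau=z_0\cdots z_k$. The nearby fibres contain the torus $|z_1|=\cdots=|z_k|=\varepsilon$. The image of $\mathcal N^k$ in homology is the annihilator of the part of weight less than $2k$ of the limit cohomology. That part is the common kernel of the residues at these points~\cite{Ste}. Hence $\gamma$ is a linear combination of the tori.

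On an affine neighbourhood of such a point, $\omega$ is represented by a relative $k$-form. Near the point this form reads
\[
\tau^{-eb}\,g(z_0,\ldots,z_k)\,\frac{dz_1}{z_1}\wedge\cdots\wedge\frac{dz_k}{z_k},
\]
where $b\ge0$ is an integer and $g$ is an algebraic power series. Its integral over the torus is $(2\pi i)^k\,\tau^{-eb}\,\mathrm{Diag}(g)(\tau)$. We may take the same $b$ at all the points. Then $\tau^{eb}f(\tau^e)$ is the diagonal of an algebraic power series in $k+1$ variables.

Two operations preserve the algebraicity of this series. The first keeps the monomials whose exponents are all divisible by $e$, and divides these exponents by $e$. The second is $g\mapsto(g-g|_{z_j=0})/z_j$. We apply the first once, and then the second $b$ times in each variable. The result is an algebraic series with diagonal $f$. By~\cite{DL}, $f$ is the diagonal of a rational function over $\C$ in $2k+2$ variables.

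Normalize its denominator to have constant term $1$. The coefficients of its numerator and denominator generate a $\Q$-algebra of finite type. Specializing this algebra to a number field leaves the diagonal equal to $f$. The average of the Galois conjugates of the specialized function is defined over $\Q$, and it also has diagonal $f$.
\end{proof}

\section{Conclusion}

We have shown that Christol's conjecture holds for almost all hypergeometric series of every order and every height. The possible exceptions of height $h$ lie in finitely many families with at most $h-3$ parameters. The series (\ref{historic}) and (\ref{example}) are particular cases.

Christol's criterion enters the proof twice. Near $\sigma=0$, it controls the support of the multivariate system. On the whole interval, and for all conjugates, it bounds the Hodge numbers of that system. The curves are obtained from Hodge theory, so the argument does not display the rational function.

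The remaining families are not settled here. For them the same construction leads to Hodge structures that may have level two or more. Grothendieck's generalized Hodge conjecture predicts that these also come from varieties of the required dimension, but we know of no way to construct such varieties.

\appendix

\section{The globally bounded series form finitely many families}

The argument below is the classical equidistribution of torsion points (compare~\cite{Bilu}).

\begin{proposition}\label{finite}
For fixed $n$ and $h$, the set $\mathcal B$ of reduced points $P$ such that $f_P$ is globally bounded is contained in a finite union of bounded families.
\end{proposition}

\begin{proof}
Embed $(\R/\Z)^{n+m}$ in $(\C^*)^{n+m}$ by the exponential map. Conjugate points become Galois conjugate torsion points, and $\mathcal B$ is Galois stable by (\ref{crit}). By Laurent's theorem~\cite{Lau}, the Zariski closure of $\mathcal B$ is a finite union of translates of subtori by torsion points. The Galois group permutes its irreducible components. By (\ref{crit}), it suffices to show that the compact part $C^1$ of each component $C$ does not meet $\Omega$.

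The set $\mathcal B\cap C$ is Zariski dense in $C$. So there is a sequence $P_\nu\in\mathcal B\cap C$ such that, for every character $\psi$ that is not constant on $C$, the order of the root of unity $\psi(P_\nu)$ tends to infinity.

Let $K$ be a cyclotomic field over which $C$ is defined. The conjugates of $P_\nu$ over $K$ lie in $\mathcal B\cap C$. For any root of unity $\zeta$, the trace of $\zeta$ from $K(\zeta)$ to $K$ is zero or a root of unity. Hence the mean of $\psi$ over these conjugates has modulus at most $1/[K(\psi(P_\nu)):K]$, which tends to $0$.

By Weyl's criterion the conjugates equidistribute in $C^1$, so $\mathcal B\cap C$ is dense in $C^1$. The set $\Omega$ is open and disjoint from $\mathcal B$. It is therefore disjoint from $C^1$.
\end{proof}

\end{document}
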